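# Almost all trees are graceful

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\varepsilon>0$, every sufficiently large $n$-vertex tree in which at least $\varepsilon n$ vertices are adjacent to leaves is graceful. No bound on the degrees is needed. It follows that the Graceful Tree Conjecture holds for almost all trees, with at most $e^{o(n)}$ exceptions among the roughly $2.96^n$ trees of order $n$. It also follows that every $n$-vertex tree is contained in a graceful tree with $(1+o(1))n$ vertices. This answers questions of Van Bussel and of Letzter, Pokrovskiy and Williams.

## 1. Introduction

An $n$-vertex tree is *graceful* if its vertices can be labelled bijectively with $0,\dots,n-1$ so that the absolute differences along the edges are $1,\dots,n-1$. The Graceful Tree Conjecture (Rosa [13], 1967) asserts that every tree is graceful.

The conjecture is known for special families, such as caterpillars [13] and trees of diameter at most five [3]; see the survey [2]. The best general results are approximate.

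* Adamaszek, Allen, Grosu and Hladký [1] proved that a tree of maximum degree $o(n/\log n)$ has an injective labelling with distinct differences if $(1+o(1))n$ labels are allowed. Thus almost all trees are *almost* graceful.
* Letzter, Pokrovskiy and Williams [7] proved that every tree has a bijective labelling with $(1-o(1))n$ distinct differences. They asked whether the degree condition in [1] can be removed.
* Van Bussel [14] showed that about $2n$ labels suffice for every tree, and asked whether the factor $2$ can be reduced. Okechukwu [11] recently showed that every tree $T$ is contained in a graceful tree with at most $2e(T)-\operatorname{diam}(T)$ edges.

Related modular problems have been solved: Ringel's conjecture for large trees [6, 9], and the harmonious labelling conjecture for large trees of bounded degree [10]. These results do not give graceful labellings.

We obtain exact graceful labellings. A *support* is a vertex adjacent to a leaf.

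**Theorem 1.** *For every $\varepsilon>0$ there is $n_0$ such that every tree with $n\ge n_0$ vertices and at least $\varepsilon n$ supports is graceful.*

**Corollary 2.** *Up to isomorphism, at most $e^{o(n)}$ trees of order $n$ are not graceful. Hence a uniformly random tree of order $n$, labelled or unlabelled, is graceful with probability $1-e^{-\Omega(n)}$.*

**Corollary 3.** *Every $n$-vertex tree is a subtree of a graceful tree with $(1+o(1))n$ vertices. In particular, it has an injective labelling from $\{1,\dots,(1+o(1))n\}$ with distinct edge differences.*

**Corollary 4.** *For fixed $\varepsilon$ and $\Delta$, a large $n$-vertex tree is graceful if it has at least $\varepsilon n$ vertices of degree at least $3$. It is also graceful if it has at least $\varepsilon n$ leaves and maximum degree at most $\Delta$.*

*Proof of the corollaries.* Let $T'$ be $T$ with its leaves deleted. A *fork* is a vertex that is a support or has degree at least $3$ in $T'$. Every leaf of $T'$ is a support. So there are at most twice as many forks as supports, and all other vertices of $T'$ have degree $2$ in $T$. This gives the first part of Corollary 4. In the second part there are at least $\varepsilon n/\Delta$ supports.

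A tree with $j$ forks arises from one of at most $4^j$ trees by subdividing edges and attaching leaves, in at most $\binom{n+2j}{2j}$ ways. So at most $e^{O(\varepsilon\log(1/\varepsilon))n}$ trees have fewer than $\varepsilon n$ supports. There are $(2.955\ldots)^{n+o(n)}$ unlabelled trees [12] and $n^{n-2}=n!\,e^{n-o(n)}$ labelled trees, which gives Corollary 2.

For Corollary 3, attach new leaves to $\lceil\varepsilon n\rceil$ distinct vertices. ∎

Theorem 1 does not settle the full conjecture: trees with $o(n)$ supports are not covered.

**Outline.** We first use up the largest differences by a direct construction, leaving some spare labels at one end of the range (Section 3). We then build an absorber from leaves (Section 4). Next we find an exact fractional labelling of the remainder and round it to an almost complete labelling (Sections 5 and 6). The absorber finishes the labelling (Section 7).

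We borrow three ideas: placing adjacent vertices in complementary intervals [1], placing vertices of large degree near an end of the range [7], and Montgomery's distributive absorption [8].

## 2. Conventions and tools

Labels may be taken from any interval of $n$ integers. The *colour* of an edge is the absolute difference of its labels. Labels and colours are called *values*; a label and a colour are different values even when they are numerically equal. A *partial labelling* is an injective labelling of some vertices under which the edges between labelled vertices have distinct colours.

Suppose Theorem 1 fails for some $\varepsilon$, and fix a sequence of counterexamples $T$ with $n\to\infty$. We pass to subsequences freely and always take $n$ large. Constants may depend on the sequence but not on $n$. We choose them from right to left:
$$\xi\ll p\ll 1/k\ll\kappa\ll\alpha\ll\theta\ll\zeta\ll\rho\ll\beta,\qquad \theta\ll\varepsilon .$$
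Here $\beta$ is the absolute constant of Lemma 11, and $\kappa$ comes from Proposition 8. Implicit constants in $O(\cdot)$ are absolute. Those in $O_*(\cdot)$ may depend on the constants above.

A *fractional matching* $\omega$ in a hypergraph is a nonnegative weighting of the edges with total weight at most $1$ at each vertex. Write $|\omega|$ for its total weight. Besides standard concentration inequalities, we use two known results.

**Theorem A** (Frankl–Rödl, Pippenger; in this form, Kahn [4]). *For all $r$ and $\tau>0$ there is $\delta>0$ with the following property. Let $\omega$ be a fractional matching in a hypergraph with edges of size at most $r$. If the edges containing any two given vertices have total weight at most $\delta$, then there is a matching of size at least $(1-\tau)|\omega|$.*

**Theorem B** (Montgomery [8, Lemma 2.8]). *For large $h$ there is a bipartite graph of maximum degree at most $40$, with classes $X$ and $Y\cup Z$ where $|X|=3h$ and $|Y|=|Z|=2h$, that has a perfect matching between $X$ and $Y\cup Z'$ for every $h$-subset $Z'$ of $Z$.*

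Vertices of linear degree will produce pairs of values with large joint weight. The following extension of Theorem A, in the spirit of [5], handles them.

**Lemma 5.** *Let $\omega$ be a fractional matching in a hypergraph with $O_*(n)$ vertices and edges of bounded size. Suppose the vertices are partitioned into blocks of bounded size, and each edge is partitioned into atoms, such that:*

* *each atom lies within a block, and is a single vertex or an edge of a fixed bipartite graph;*
* *the atoms of an edge lie in distinct blocks;*
* *the edges meeting any two given blocks have total weight $o(1)$, uniformly.*

*Then there is a matching of size at least $|\omega|-o(n)$.*

*Proof.* Let $r$ bound the edge size and fix $\tau>0$. Let $p_A$ be the total weight of the edges having $A$ as an atom. Delete the edges having an atom with $p_A<\tau$, keeping the numbers $p_A$ unchanged. This loses weight $O_*(\tau n)$.

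Regard singleton atoms as pendant edges. Then the $p_A$ within one block form a fractional matching in a bipartite graph, which is a convex combination of matchings. So, independently in each block, we can choose a random family of disjoint atoms that contains each $A$ with probability $p_A$. Put
$$\omega'(e)=\omega(e)\prod_{A\text{ atom of }e}\frac{\mathbf 1[A\text{ chosen}]}{p_A},$$
so that $\mathbb E\,\omega'(e)=\omega(e)$.

Let $L_A$ be the total $\omega'$-weight at the atom $A$. Given that $A$ is chosen, $L_A$ has mean at most $1$. Two of its terms are independent unless their edges meet a second common block, so its variance is at most $r\tau^{-2r}o(1)$. Hence $\mathbb E\,L_A\mathbf 1[L_A>1+\tau]=o(1)$.

Delete the edges at atoms with $L_A>1+\tau$, and divide $\omega'$ by $1+\tau$. Treating the chosen atoms as vertices, we get a fractional matching with pair weights $o(1)$ and expected total weight at least $|\omega|-O_*(\tau n)$. Apply Theorem A and let $\tau\to0$. ∎

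**Lemma 6.** *There is a set $S$ of non-leaves with $1\le |S|\le 2n/k$ such that each component of $T-S$ has at most $k$ vertices, and each vertex outside $S$ has at most one neighbour in $S$.*

*Proof.* Root $T$ at a non-leaf. Repeatedly take a lowest vertex whose remaining subtree has more than $k$ vertices, put it in $S$, and delete that subtree. This selects at most $n/k$ vertices. Then repeatedly add any vertex with at least two neighbours in $S$. Each addition reduces the number of components of $T[S]$, so $|S|$ at most doubles. ∎

Call the components of $T-S$ *pieces*, and root $T$ at a vertex of $S$. The top vertex of a piece is its *root*, and its parent lies in $S$. Apart from these root edges, there are at most $|S|$ edges between $S$ and the pieces; call them *extra*.

**Lemma 7.** *Let $s_1,s_2,\dots$ be any ordering of $S$. Let $z$ be even, and let $H$ be a set of integers with $|H\cap[z,z+r)|\le r/4$ for all even $r>0$. Then $S$ has a partial labelling $\phi$ by even integers outside $H$ with $\phi(s_1)=z$ and $z\le\phi(s_i)\le z+40i$.*

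*Proof.* List $S$ in rounds. In round $i$, list $s_i$ if it is not yet listed, and then keep listing vertices of $S$ that have at least two listed neighbours. The vertices listed in one round form a connected set, so every vertex has at most two neighbours earlier in the list. Counting components as in Lemma 6, $s_i$ is among the first $2i$ vertices listed.

Label greedily in this order, always using the least permitted label from $z$ upwards. At the $j$th vertex, fewer than $5j$ labels would repeat a label or a colour. The interval $[z,z+20j)$ has at least $5j$ even integers outside $H$. ∎

## 3. The largest colours

If some vertex outside $S$ has even degree, let $P^*$ be a piece containing one. Otherwise let $P^*$ be any piece. We save $P^*$ for a parity correction at the end. From now on $s_1,s_2,\dots$ lists $S$ in order of decreasing degree.

Given an integer $N$, write $I=[0,N]$, and define the *depth* of a number $u$ to be $\min(u,N-u)$.

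**Proposition 8.** *For every small $\alpha>0$ there is $\kappa>0$ such that the following holds for every large constant $k$. There are integers $N\ge(1-\alpha)n$ and $m\ge\kappa n$, an interval $V\supseteq[0,N+m]$ of $n$ integers with even least element, a set $W\subseteq V(T)\setminus S$, and a partial labelling $\phi:S\cup W\to V$ such that:*

* **(S1)** *all colours in $(N,n-1]$ are used, and the only other colours used are those on edges within $S$;*
* **(S2)** *for each $r\ge m$, at most $\alpha r$ used labels in $[0,N+m]$ have depth at most $r$;*
* **(S3)** *each $\phi(s_i)$ is even and lies in $[0,80i]$;*
* **(S4)** *the pieces meeting $W$ have at most $\alpha n$ vertices in total and do not include $P^*$, and each unlabelled vertex has at most one neighbour in $W$.*

*Proof.* It suffices to prove this with $O(\alpha)$ in place of $\alpha$ in the conclusions. We start with the labels $0,\dots,n-1$. To place a vertex *low at height $a$* is to label it $a$. To place it *high at height $b$* is to label it $n-1-b$. An edge joining two such vertices has *rank* $a+b$ and colour $n-1-(a+b)$. We need to use an initial interval of ranks.

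Let $d'(v)$ be the number of non-leaf neighbours of $v$. We may assume that for every integer $D$ the limit
$$\mu_D=\lim_{n\to\infty}\frac1n\sum_{v:\,d'(v)>D}d'(v)$$
exists. It is nonincreasing in $D$.

**Case 1: for some $c>0$, we have $\mu_D>c$ for all $D$.**

Vertices outside $S$ have degree at most $k$, so $\sum_{s\in S}d'(s)\ge cn$. Hence at least $cn-4|S|$ pieces have at least two vertices and no extra edge. From these discard $P^*$ and the pieces with more than $4/c$ vertices. Then discard those attached to a vertex of $S$ that carries fewer than $10^4$ of the remaining ones. At least $cn/2$ remain.

Choose $K$ of them, with $\alpha cn\le K\le2\alpha cn$, so that each of their attachment vertices $u_1,\dots,u_J$ carries at least $10^4$ chosen pieces. The chosen pieces have $O(\alpha n)$ vertices.

Apply Lemma 7 with $z=0$ and $H=\emptyset$ to the order $u_1,s_1,u_2,s_2,\dots$, ignoring repetitions. This gives (S3). After renumbering, the labels $a_j$ of the $u_j$ satisfy $0=a_1<a_2<\cdots$ and $a_j\le80j$. Put $m=a_{J+1}=\lfloor\alpha K\rfloor$.

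Let $B_j\ge10^4j$ count the chosen pieces attached to $u_1,\dots,u_j$. Place the roots of those attached to $u_j$ high, at heights $B_{j-1},\dots,B_j-1$. The unused ranks below $K+m$ then form the intervals
$$[B_j+a_j,\;B_j+a_{j+1}),\qquad 1\le j\le J.$$

Treat these ranks in increasing order. For a rank $s$ in the $j$th interval, take a root not taken before, at a height $b\le B_j/2$ such that $s-b$ is odd and unused. Give one of its children the label $s-b$. At least $B_j/4-1$ heights have the correct parity, and earlier choices exclude fewer than $2a_{j+1}<B_j/4-1$ of them. So this is possible.

Put $N=n-1-K-m$. The placed roots have labels above $N+m$. The last interval of ranks uses at most $m$ labels, all of depth at least $K/2$. At most $81|S|$ other labels in $[0,N+m]$ are used. This gives (S2), and (S1) and (S4) hold by construction.

**Case 2: $\mu_D\to0$.**

In this case a sufficiently small linear-sized set of vertices has arbitrarily small linear total degree in $T'$. Iterating gives:

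**(U)** For all $c>0$ and $r$ there is $c'>0$ such that any set of at most $c'n$ vertices of $T'$ has total degree at most $cn$ in $T'$, and has at most $cn$ vertices of $T'$ within distance $r$.

*Finding paths.* Put $L=\lceil\alpha^{-2}\rceil$. Temporarily root $T'$ at a fork. For each other fork $v$, let $v^+$ be the nearest fork above it. The paths from $v$ to $v^+$ are edge-disjoint. So, for any linear-sized set of forks, linearly many of these paths have bounded length, and by (U) their upper ends form a linear-sized set.

Start from the supports and apply this $2L+1$ times. We obtain linearly many paths in $T'$ with distinct top vertices, all of the same bounded order $\ell$, and each with $2L$ forks in its interior. Each such fork has a neighbour in $T$ off the path; fix one and call it the fork's *hair*. Orient each path so that at least $L$ of these forks lie in its first half.

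By (U), for a suitable constant $D$, at least half of the top vertices have no vertex of $T'$-degree above $D$ within distance $2\ell+4$. So we can greedily select $2cn$ paths that, together with their hairs, are at mutual distance at least $3$. Here $c>0$ does not depend on $k$. By (U) again, for large $k$ at least $cn$ of them, with their hairs, avoid $S$, the neighbours of $S$, and $P^*$.

The pieces $P$ containing at least $c|P|/2$ of these paths together contain at least $cn/2$ of them. Taking such pieces one at a time, we find $J_0=\lfloor\alpha cn\rfloor$ paths lying in pieces with $O(\alpha n)$ vertices in total. We label these paths and some of their hairs, so (S4) will hold.

*Labelling the paths.* Concatenate the paths as $v_0,\dots,v_{K-1}$, where $K=J_0\ell$. Vertices of even index will be low, and those of odd index high. We maintain two heights, a low *front* $a$ and a high front $b$, and call $s=a+b$ the *time*. Start with $a=b=0$, placing $v_0$ and $v_1$ at height $0$.

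In each step, let $v_i$ be the first unplaced vertex, and advance the front on its side by one. If the new height is occupied by a hair, the step is a *skip*. Otherwise place $v_i$ there; the step is a *break* if $v_i$ begins a new path. If the step is neither a skip nor a break, the edge $v_{i-1}v_i$ has rank $s$.

After a skip or a break we *patch* rank $s$, as follows. Let $J$ be the number of breaks so far. Choose a fork $x=v_j$, with $j\le J\ell/2$, whose hair is unplaced. Place the hair on the side opposite $x$, at height $s-\operatorname{height}(x)$; we require this position to be unused. At least $J\ell/5$ path vertices have been placed after $x$ on its side, so this position is at least $J\ell/5$ beyond the front.

We show inductively that patching is possible and that there are at most $50J$ patches, including the current one. Skips are at most as numerous as earlier patches, so $s\le(J+1)\ell+50J\le3J\ell$. Thus a hair placed at time $s$ is not skipped before time $16s/15$.

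Each break starts a chain of patches, each caused by skipping the hair of the previous one. The $j$th chain starts at time at least $j\ell/2$. So the number of patches is at most
$$\sum_{j\le J}\bigl(1+16\log(6J/j)\bigr)\le50J .$$
There are at least $LJ/2$ forks with hairs in the permitted range, and at most $50J$ have been used. At most $J$ hairs lie beyond the fronts, one per chain, and each blocks at most one choice of $x$. So a choice remains.

When all paths are placed, exactly the ranks $0,\dots,s$ are used. Let $H$ be the set of labels of the low hairs beyond the front, so $|H|\le J_0$. Put $m=\lfloor J_0/\alpha\rfloor\le\alpha K$. Without moving the fronts, patch the ranks $s+1,\dots,s+2m$ using forks $v_j$ with $j\le K/2$. This is possible because $LJ_0/2>51J_0+4m$. These last hairs are at least $K/5$ beyond the fronts. Put $N=n-2-s-2m$, so that $n-N=O(\alpha n)$.

*Labelling $S$.* Let $z_0\in\{a+1,a+2\}$ be even. Choose an even $z\ge z_0$ maximising $|H\cap[z_0,z)|-(z-z_0)/4$. Then $z\le z_0+4J_0$, and Lemma 7 applies. The labels it gives to $S$ lie below the last $2m$ hairs.

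We have $z>a$ and $n-1-b-m\le z+N+m<n-1-b$. So $[z,z+N+m]$ contains no path vertex. Now subtract $z$ from every label. The last $2m$ hairs have depth at least $K/10$, and at most $J_0+|S|=O(\alpha m)$ other labels in $[0,N+m]$ are used. This gives (S2), and (S1) and (S3) hold by construction. ∎

Fix this labelling. For a colour $c\in[1,N]$, apply (S2) with $r=\min(N-c+m,N)$ to the pairs $(x,x+c)$ with $0\le x\le r$. This gives:

* **(S5)** For each $c\in[1,N]$, there are at least $m/3$ even $x\in I$ such that $x$ and $x+c$ are unused labels.

## 4. A reservoir and an absorber

Put $D=\lceil4/\varepsilon\rceil$ and $p_1=\kappa p^{D+2}/10$. Form a set $R$ by including each unused value independently with probability $p$. With high probability, $R$ has between $pn/2$ and $2pn$ values of each kind, and the following hold for every set $B\subseteq V$ with $|B|\le D$.

* **(R1)** There are at least $p_1n$ labels $x\in R$ of each parity for which the colours $|x-b|$, $b\in B$, are distinct members of $R$.
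* **(R2)** If $B\subseteq I$ and $c\in[1,N]$, there are at least $p_1n$ even $x$ for which the labels $x,x+c$ lie in $R$ and the colours $|x-b|$, $b\in B$, are distinct members of $R$.

Indeed, at most $|S|$ colours in $[1,N]$ are used. So before sampling there are at least $n/8$ candidates for (R1) in the middle third of $I$, and by (S5) at least $m/4$ candidates for (R2). Each survives with probability at least $p^{D+2}$, and each value affects at most $2D$ candidates. McDiarmid's inequality and a union bound give the claim. Fix such a set $R$.

At least $\varepsilon n/2$ supports have degree at most $D$. So at least $\varepsilon n/(3k)$ pieces other than $P^*$ avoid $W$ and contain such a support. In each of these pieces select one such support and one of its leaves.

Declare $q=\lfloor p_1n/(20D^2)\rfloor$ of these pairs *reserved*, and the others *spare*. Let $q'\le Dq$ be the sum of the degrees of the reserved supports.

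**Proposition 9.** *We can extend the labelling to $O(pn)$ spare supports, with labels in $I$, and find a set $Q\supseteq R$ of $O(pn)$ unused values, with the following properties. Let $A$ be the set of selected leaves of these supports.*

1. *$Q$ consists of $|A|+2q$ labels and $|A|+q'$ colours.*
2. *Suppose the labelling extends to a partial labelling $\phi$ of $T-A$ that uses exactly $2q$ labels and $q'$ colours from $R$, and nothing else from $Q$. If*
$$\sum_{v:\ \deg v\text{ even}}\phi(v)\equiv0\pmod2, \tag{1}$$
*then $T$ is graceful.*

*Proof.* We work with three types of *element*. A *slot* is the label of a spare support, a *leaf label* is a label set aside for $A$, and the third type is a colour. Labels in $R$ count as leaf labels.

A *triple* consists of a slot $x$, a leaf label $y$ and the colour $|x-y|$. Its sum is even. A set of elements is *tileable* if it can be partitioned into triples.

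To create a slot $x\in I$, we give the label $x$ to a new spare support. If that support has a neighbour in $S$ with label $\sigma$, this also uses the *side colour* $|x-\sigma|$. All new values, including side colours, must be distinct and *fresh*: unused, outside $R$, and not chosen before.

We will choose $O(pn)$ values in all. So at any time at most $3\alpha n$ labels are not fresh. Apart from the labels of $S\cup W$ and the colours above $N$, at most $\alpha m$ values are not fresh. In particular, we can create an element of any type and parity. Using the middle third of $I$, we can also create a triple with any prescribed parities of even sum.

*Switchers.* Let $u,u'$ be distinct elements of the same type and parity. We construct a set $G(u,u')$ of $O(1)$ new elements that becomes tileable when either $u$ or $u'$ is added.

For leaf labels, choose new leaf labels $v,v'$ of the same parity as $u$, in the middle third of $I$. For each consecutive pair in the sequence $u,v,v',u'$, create a slot at its midpoint and the colour equal to half its distance. This slot and colour form a triple with either member of the pair. So we can cover either $\{u,v,v'\}$ or $\{v,v',u'\}$.

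For slots, use the same construction with the roles of slots and leaf labels exchanged.

In both constructions, every new value is, up to sign, a nonconstant affine function of $(v,v')$. No two of the same kind agree identically; for side colours this uses that $u$ and $u'$ are not labels of $S$. So only $O(\alpha n^2)$ choices of $(v,v')$ fail, and a valid choice exists.

For colours, use (S5) to create even slots $x,x'$ and leaf labels $y=x+u$ and $y'=x'+u'$. Put
$$G(u,u')=\{x,y,x',y'\}\cup G(x,x')\cup G(y,y').$$
When $u$ is added, use the triple $(x,y,u)$ and give $x'$ and $y'$ to the two switchers. The case of $u'$ is symmetric.

*Gadgets.* Call a set $F$ of elements *balanced* if it splits into parts, each having even sum and containing one element of each type. For each part, create a triple with the same parities, and three switchers between corresponding elements. Let $G(F)$ be the union of everything created.

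Then $G(F)$ is tileable: give the elements of the new triples to the switchers. Also $G(F)\cup F$ is tileable: give the elements of $F$ to the switchers, and use the new triples.

*The absorber.* Apply Theorem B with $h$ equal to the number of labels in $R$ minus $2q$. Identify the labels of $R$ with a subset of $Z$, delete the rest of $Z$, and identify $Y$ with new leaf labels. Do the same for the colours of $R$, with $q'$ in place of $2q$ and with new colours for $Y$.

Call the vertices of the two classes $X$ *label units* and *colour units*, and number all units $1,\dots,M$. Create sets $\Lambda_0,\dots,\Lambda_M$ of leaf labels. The sets $\Lambda_0$ and $\Lambda_M$ are singletons, and each other $\Lambda_i$ has one even and one odd label.

Give each unit its own *padding* of new elements:

* a label unit gets three slots of parities $0,0,1$ and three colours of parities $0,0,1$;
* a colour unit gets two slots of parities $0,1$ and one colour.

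An *option* for unit $i$ is a set of even sum consisting of its padding, one of its neighbours in the bipartite graph, one member of $\Lambda_{i-1}$ and one member of $\Lambda_i$. Each unit has at most $160$ options.

Every option is balanced. For a label unit, the three leaf labels have parities $0,0,0$ or $0,1,1$ in some order, and both patterns arise by pairing the slots with the colours. For a colour unit, pair the two colours with the two leaf labels arbitrarily. The two pair sums have different parities, so the slots can be assigned to match.

Create $G(F)$ for every option $F$. Let $Q$ consist of $R$ and all leaf labels and colours created as elements. Each $G(F)$ has equally many elements of the three types, and counting the remaining elements gives property 1.

*Absorbing.* Let $\phi$ be as in property 2. By counting, its unused values are exactly the unused members of $Q$. We must tile these together with the slots.

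First we check that these elements have even total sum. The least element of $V$ is even, so the sum of all labels and all colours is even. Modulo $2$, the sum of the unused values therefore equals the sum of the used values, which is
$$\sum_{v\notin A}(1+\deg v)\phi(v)-\sum_{\text{slots }x}x.$$
So the total is even by (1).

By Theorem B, the units can be matched perfectly to the unused elements of the two bipartite graphs. Go through the units in order. Unit $i$ takes its padding, its matched element and the remaining member of $\Lambda_{i-1}$. If $i<M$, it also takes the member of $\Lambda_i$ that makes its sum even.

Unit $M$ takes the only member of $\Lambda_M$. Its sum is even too, because the total, the other units' sums and the sums of all gadgets are even. So every unit has taken an option. Tile $G(F)\cup F$ for the options taken, and $G(F)$ for all other options. ∎

## 5. Fractional matchings of leaves

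In this section the *elements* are a slot for each integer in $I$, a leaf label for each integer in $V$, and the colours in $[1,N]$. A *pair* $(x,y)\in I\times V$ with $1\le|x-y|\le N$ *contains* the slot $x$, the leaf label $y$ and the colour $|x-y|$. Two elements lie in at most two common pairs.

Given weights on pairs, the *load* of an element is the total weight of the pairs containing it. A function on elements is *consistent* if its sums over the three types are equal. Loads are always consistent.

Let $\mathcal G$ be the set of pairs in $I\times I$ with colour at most $N/2$.

**Lemma 10.** *Let $e$ be a consistent function supported on the elements occurring in $\mathcal G$, with $|e|\le1$. Then $e$ is the load of a real weighting of $\mathcal G$ whose weights are $O(1/N)$.*

*Proof.* Spread $e(c)$ evenly over the more than $N$ pairs of each colour $c$. The remaining function vanishes on colours, is $O(1)$, and has sum zero on slots and on leaf labels.

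Consider its sums over odd slots and over odd leaf labels. Moving a unit of weight from even–even to odd–odd pairs of one even colour changes these two loads by $(1,1)$. Moving a unit from even–odd to odd–even pairs of one odd colour changes them by $(1,-1)$. Spread such moves evenly over all relevant colours and pairs. With weights $O(1/N)$, we reduce to a function $e=O(1)$ that vanishes on colours and has sum zero on each parity class of slots and of leaf labels.

For distinct leaf labels $y,y'$ in a parity class $C$, give the pair $\bigl((y+y')/2,\,y\bigr)$ the weight $(e(y)-e(y'))/|C|$. This gives $y$ the load $e(y)$. The contributions of $(y,y')$ and $(y',y)$ cancel on slots and on colours. Treat the slots symmetrically. ∎

Let $C_r$ consist of the slots and leaf labels in $I$ of depth at most $r$, together with the colours $c\ge N-r$. Put $f_0=1$ on slots and on leaf labels in $I$, and $f_0(c)=2(1-c/N)$ on colours. Up to $O(1/N)$, this is the load of the constant weighting $1/N$ on $I\times I$.

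**Lemma 11.** *There is an absolute constant $\beta>0$ with the following property. Suppose $|V\setminus I|\le\beta N$. Let $f$ be a consistent function with $0\le f\le O_*(1)$ such that:*

1. *$\sum_{u\in C_r}|f(u)-f_0(u)|\le\beta r$ for all $r\ge\beta m$;*
2. *$f\ge1$ on all but at most $\beta m$ leaf labels in $(N,N+m]$, and $f$ has sum at most $\beta N$ on $V\setminus I$.*

*Then $f$ is the load of a nonnegative weighting $\nu$ with $\nu(x,y)=O_*(f(x)/n)$, where $f(x)$ is the value at the slot $x$.*

*Proof.* Let $\beta=\eta^2$ with $\eta$ small. Implicit constants in $O(\cdot)$ in this proof do not depend on $\eta$. We regard $f$ as a demand. Call an element *good* if $f_0$ is defined there and $|f-f_0|\le\eta$. For $r\ge\beta m$, all but at most $\eta r$ elements of $C_r$ are good.

*Stage 1: colours $c>N/2$.* Write $s=N-c$.

If $s<\beta m$, spread $f(c)$ evenly over the pairs $(x,x+c)$ in which $x\in[m/2,m]$ is a good slot and the leaf label has demand at least $1$. These leaf labels lie in $(N,N+m]$, and there are at least $m/3$ such pairs. These colours have total demand $O(\beta^2m)$, so each slot or leaf label receives load $O(\beta^2)$.

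If $s\ge\beta m$, there are $2(s+1)$ pairs of colour $c$ in $I\times I$, and in each of them the two depths sum to $s$. Spread $f(c)$ evenly over those whose slot and leaf label are both good and of depth at least $\eta s$. There are $(1+O(\eta))2s$ such pairs, so each gets weight
$$(1+O(\eta))\left(\frac1N+\frac{f(c)-f_0(c)}{2s}\right).$$

Consider a good slot or leaf label of depth $d$. It lies in at most one of these pairs for each $s$, and only when $d\le s\le d/\eta$. By condition 1, the second terms contribute $O(\beta/\eta)=O(\eta)$ to its load. So its load is at most $1/2-d/N+O(\eta)$.

If $d\ge\eta N$, it lies in such a pair for all but $O(\eta N)$ values $s\in[d,N/2)$. Its load is then equal to $1/2-d/N+O(\eta)$. In particular, no demand is exceeded in this stage.

*Stage 2: exceptional elements.* The *core* consists of the good slots and leaf labels of depth at least $\eta N$, and the good colours at most $N/2$. Apart from the colours already served, there are $O(\eta N)$ other elements, with total demand $O(\eta N)$.

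Each of them lies in at least $N/3$ pairs whose other two elements are in the core. Spread its remaining demand evenly over these pairs. Each core element receives load $O(\eta)$.

*Stage 3: the core.* Add weight $1/N$ to every *core pair*, meaning a pair whose three elements are in the core. A slot or leaf label of depth $d\ge0$ lies in $N/2+d+O(1)$ pairs of $\mathcal G$. A colour $c\le N/2$ lies in $2(N-c)+2$ of them. For a core element, only $O(\eta N)$ of these pairs are not core pairs. Hence the remaining signed demand $e$ is $O(\eta)$. It is consistent and supported on the core.

Apply Lemma 10 to $e$, and add the resulting weights on core pairs only. The new remaining demand is again consistent and supported on the core. Its maximum modulus is at most $O(\eta)\|e\|_\infty\le\|e\|_\infty/2$. Iterating, the corrections converge and meet the demand exactly. They total $O(\eta/N)$ on each core pair, so all weights stay nonnegative.

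Finally, all weights are $O_*(1/n)$, and good slots have demand at least $1/2$. Any other slot $x$ is used only in Stage 2, with weights at most $3f(x)/N$. ∎

## 6. Labelling almost all pieces

Call a piece *special* if it meets $W$, contains a reserved support, or contains a support labelled in Proposition 9. The other pieces are *ordinary*; they include $P^*$. The special pieces have at most $2\alpha n$ vertices.

Label the remaining vertices of the special pieces from the top down, except for $A$ and the reserved pairs. Use labels in $[N/3,2N/3]$ and colours at least $N/100$, avoiding $Q$. Each vertex has at most three labelled neighbours at its turn. So at most $6N/100+O(\alpha n)$ labels are excluded, and this is possible. All values used here have depth at least $N/100$.

Call a value *available* if it is now unused and outside $Q$. From (S1), (S2) and Proposition 9 we get:

* **(A1)** For $r\ge m$, only $O(\alpha r)$ labels in $[0,N+m]$ and colours in $[1,N]$ of depth at most $r$ are unavailable.
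* **(A2)** The number of available labels equals the number of vertices in ordinary pieces. The number of available colours equals the number of edges meeting ordinary pieces.

**Proposition 12.** *The partial labelling extends, using only available values, to all but at most $\xi n$ ordinary pieces.*

*Proof.* We define a random labelling of each ordinary piece so that every available value is used exactly once in expectation. Then we apply Lemma 5.

Among the leaves of $T$ whose supports lie in ordinary pieces, declare $\lfloor\theta N\rfloor$ *free* and the others *shifted*. There are $\lambda N$ shifted leaves, where $\lambda\ge\varepsilon/2$. The *body* consists of the vertices of the ordinary pieces and the edges meeting them, except for the free leaves and their edges.

**Step 1: nominal positions.** We bias the body slightly towards large colours, so that what is left for the free leaves is close to $\theta f_0$.

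Let $aN$ be the number of ordinary pieces. Let $b_0N$ and $b_1N$ count the body vertices at even and odd distance from the roots of their pieces. Thus $b_0+b_1=1-\theta+O(\alpha)$. On $[0,1]$ define
$$g(u)=\begin{cases}(1-\rho)(2u-1)/a,&a\ge\zeta,\\ 2(1-\rho)\bigl(2|2u-1|-1\bigr),&a<\zeta,\end{cases}$$
$$\chi(u)=\frac1\lambda\int_0^u\bigl(b_0g(v)+b_1g(1-v)\bigr)\,dv,\qquad \Phi(u)=u+\theta\chi(u).$$
The functions $g$ and $\chi'$ are bounded and Lipschitz, with constants depending only on $\varepsilon$ and $\zeta$. Since $\int_0^1 g=0$, the map $\Phi$ is an increasing bijection of $[0,1]$ with $|\Phi'-1|\le1/10$.

For each ordinary piece choose $t\in[0,1]$ with density $1+\theta g$. A body vertex gets *nominal position* $t$ or $1-t$, according as its distance from the root is even or odd. For a shifted leaf, apply $\Phi$ to this position. The nominal position of an edge inside the piece is the absolute difference of those of its ends. An edge to $S$ has the nominal position of its end in the piece.

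For a function $\psi$, write $\psi^*(u)=\frac12\bigl(\psi(\frac{1+u}2)+\psi(\frac{1-u}2)\bigr)$. Up to terms of order $\theta^2$, which are $O(\zeta\theta)$, the nominal positions have the following densities.

| Object | Density at $u$ |
|---|---|
| unshifted vertex, at even or odd distance | $1+\theta g(u)$ or $1+\theta g(1-u)$ |
| shifted leaf | the same, minus $\theta\chi'(u)$ |
| edge inside a piece, not at a shifted leaf | $1+\theta g^*(u)$ |
| edge at a shifted leaf | $1+\theta g^*(u)-\frac\theta2(\chi')^*(u)$ |
| edge from a root to $S$ | $1+\theta g(u)$ |

Each line is a change of variables. For the fourth, a leaf moved from $v$ to $\Phi(v)$ gives the signed difference $2v-1+\theta\chi(v)$, whose derivative is $2+\theta\chi'(v)$.

Sum these densities and divide by $N$. For the body vertices the first-order terms cancel, by the choice of $\chi$. For the body edges, use $\lambda(\chi')^*=(b_0+b_1)g^*$, and note that extra edges contribute only $O(1/k)$. The sum for edges is
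$$1-\theta+\theta\bigl((\tfrac12-a)g^*+ag\bigr)+O(\zeta\theta).$$
If $a\ge\zeta$, then $g^*=0$. If $a<\zeta$, then $g^*(u)=2(1-\rho)(2u-1)$ and $|g|\le2$. So in both cases, up to $O(\zeta\theta)$, the sums for body vertices and body edges are
$$\tau_Y=1-\theta,\qquad \tau_Z(u)=1-\theta+\theta(1-\rho)(2u-1).$$
The corresponding sum for the supports of free leaves, counted with multiplicity, is $\tau_X=\theta$, with the same error.

Define $\tau$ on elements to be $\tau_X$ on slots, $\tau_Y$ on leaf labels in $I$, and $\tau_Z(c/N)$ on the colour $c$.

**Step 2: labels for the body.** Put $w=\lceil160n/k\rceil$ and $\gamma=\sqrt\alpha$. Then $w\le\alpha m$, and the labels of $S$ lie in $[0,w]$.

Every nominal position is one of seven functions $\psi(t)$:
$$t,\quad1-t,\quad\Phi(t),\quad\Phi(1-t),\quad|2t-1|,\quad|\Phi(t)-1+t|,\quad|\Phi(1-t)-t|.$$
Each has at most two monotone parts, on which $|\psi'|\ge1/2$. Also, the depth of $N\psi(t)$ is at most three times the depth of $Nt$.

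Call $t$ *clear* if, for all seven functions, $N\psi(t)$ has depth at least $4w$ and lies within $3w$ of at most $\gamma w$ unavailable values. A given value is within $3w$ of $N\psi(t)$ for a set of $t$ of measure $O(w/N)$. By (A1) and Markov's inequality, for all $r\ge\beta m$,
$$\text{the non-clear }t\text{ with }\operatorname{depth}(Nt)\le2r\text{ have measure }O(\gamma r/N). \tag{2}$$
Condition $t$ on being clear. This multiplies its density by at most $1+O(\gamma)$.

Given $t$, label the body vertices of the piece from the top down. For a vertex with nominal position $u$, consider the available labels within $w$ of $Nu$ that give available colours on its edges to its parent and to $S$. Choose one uniformly. For now we allow values to repeat.

Each such colour is within $2w$ of $N$ times the nominal position of its edge, and it determines the new label. So at most $3\gamma w$ labels are excluded, and each label has conditional probability at most $(1+O(\gamma))/(2w)$.

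Define $\ell$ on elements as follows, summing over all ordinary pieces. For a slot $x$, it is the expected number of free leaves whose support gets label $x$. For a leaf label or a colour, it is the expected number of body vertices or body edges getting that value.

Given $t$, a body vertex or edge with nominal position $\psi(t)$ gets the value $j$ with probability at most $K(j-N\psi(t))$. Here $K$ is supported on $[-3w,3w]$, has integral $1+O(\gamma)$, and does not depend on $t$. For a vertex, $K$ is a multiple of the indicator of $[-w,w]$. For an edge to $S$, it is a translate of this. For an edge inside a piece, it is a multiple of $\max(0,2w+1-|\cdot|)$.

The densities in Step 1 are within $O(\zeta\theta)$ of $1$-Lipschitz functions. Integrating over $t$ and summing therefore gives
$$\ell\le\tau+O(\zeta\theta)\quad\text{pointwise}. \tag{3}$$

For a lower bound, let $r\ge\beta m$. Consider a vertex for which $N\psi(t)$ has depth at most $r-3w$, or an edge for which $N\psi(t)\ge N-r+3w$. In either case $\operatorname{depth}(Nt)\le2r$, and if $t$ is clear the actual value lies in $C_r$. By (2) and Step 1,
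$$\sum_{C_r}\ell\ \ge\ \sum_{C_r}\tau-O(\zeta\theta r+\gamma r+w).$$
Together with (3), this yields
$$\sum_{C_r}|\ell-\tau|=O(\zeta\theta r)\qquad(r\ge\beta m). \tag{4}$$

**Step 3: labels for the free leaves.** Put $f=\ell/\theta$ on slots. On leaf labels and colours, put $f=(1-\ell)/\theta$ if the value is available, and $f=0$ otherwise.

Since $\tau\le1-\rho\theta$ and $\zeta\ll\rho$, inequality (3) gives $0\le f\le1/\theta$. By (A2), $f$ is consistent.

On leaf labels in $I$ and on colours, $(1-\tau)/\theta$ differs from $f_0$ by at most $\rho$. So (4) and (A1) give $\sum_{C_r}|f-f_0|=O(\rho r)\le\beta r$ for all $r\ge\beta m$.

The body uses no labels outside $I$, so $f=1/\theta$ on the available labels there. The remaining hypotheses of Lemma 11 follow from (A1) and $|V\setminus I|\le\alpha n$.

Let $\nu$ be given by Lemma 11. Independently for each free leaf, if its support has label $x$, give it the label $y$ with probability $\nu(x,y)/f(x)$, where $f(x)$ is the value at the slot. The free leaves use each value $u$ exactly $\theta f(u)$ times in expectation. So **every available value is now used exactly once in expectation**, and no other value is used.

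Moreover, given all earlier labels in its piece, each vertex receives any particular label with probability $O_*(1/n)$. In particular, a piece repeats a value with probability $O_*(1/n)$.

**Step 4: rounding.** Form a hypergraph whose vertices are the ordinary pieces and the available values. Each outcome for a piece with no repeated value gives a hyperedge, consisting of the piece and the values used. Weight it by its probability.

Hyperedges have size at most $3k+1$. The weights form a fractional matching of total weight $aN-O_*(1)$. A matching in this hypergraph extends our partial labelling.

Fix two distinct objects, vertices or edges, belonging to or meeting one piece. Prescribing both their values restricts two vertex labels, each to a bounded number of choices given the earlier labels. So it has probability $O_*(1/n^2)$. The only exception is a vertex $v$ together with an edge $vs$, where $s\in S$. In that case the two values determine $\phi(s)$, hence $s$, and their total weight from such coincidences is $O_*(\deg(s)/n)$.

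Let $d_i\le2n/i$ be the $i$th largest degree in $T$, so that $\deg(s_i)\le d_i$. We may assume that $d_i/n$ converges for each $i$; the limits sum to at most $2$. So there are a constant $i_0$ and a sequence $i_1\to\infty$ with $\sum_{i_0<i\le i_1}d_i\le\xi n/3$. Delete the pieces adjacent to a vertex $s_i$ with $i_0<i\le i_1$.

In each remaining hyperedge, for every edge $vs_i$ with $i\le i_0$, let the label of $v$ and the colour of $vs_i$ form one atom. All other atoms are singletons. For any two hypergraph vertices, the hyperedges containing them in different atoms now have total weight $O_*(1/n+1/i_1)=o(1)$.

Let $B=\lceil300i_0/\xi\rceil$. For each integer $j$, let the available labels and colours in $[jB,(j+1)B)$ form a block. Let each piece be a block by itself.

By (S3), an atom can meet two blocks only if its label has residue less than $80i_0$ modulo $B$. Deleting the hyperedges with such an atom loses weight at most $\xi n/3$. Deleting those with two atoms in one block loses weight $o(n)$.

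Lemma 5 now applies, since every two-element atom joins a label to a colour. It gives a matching of size at least $aN-\xi n$. ∎

## 7. Proof of Theorem 1

Apply Proposition 12, and erase the labels of $P^*$ if it was labelled. Suppose the unlabelled ordinary pieces have $n_1$ vertices and meet $n_2$ edges. By the choice of $\xi$,
$$n_1+n_2\le3k(\xi n+1)\le q.$$
By (A2), exactly $n_1$ available labels and $n_2$ available colours are still unused. Call these values *leftover*.

We now label everything outside $A$, using all leftover values and otherwise only values from $R$. We will use $2q+q'\le3Dq$ values from $R$. Each excludes at most $2D$ choices in (R1) or (R2), and $6D^2q<p_1n$. So a choice remains at every step.

First label the unlabelled ordinary pieces from the top down using (R1). Each vertex has at most two labelled neighbours at its turn.

At the last vertex of even degree in this stage, choose the parity of its label so that the labels given so far to vertices of even degree have even sum. If this stage has no such vertex, then by the choice of $P^*$ all vertices of even degree lie in $S$, and their labels are even.

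Next assign each leftover value to a different reserved pair. Apart from its selected leaf, all neighbours of a reserved support are already labelled, with labels in $I$. Give each reserved support an even label, as follows.

* If the pair is assigned a label $y$, give $y$ to the leaf and label the support using (R1).
* If it is assigned a colour $c$, use (R2) to label the support $x$ and the leaf $x+c$.
* If it is assigned nothing, label the support and then the leaf using (R1).

We now have a partial labelling of $T-A$ satisfying (1). From $R$ it uses exactly $n_1+(2q-n_1)=2q$ labels and $n_2+(q'-n_2)=q'$ colours. It uses nothing else from $Q$. By Proposition 9, $T$ is graceful. This contradicts the choice of $T$ and proves Theorem 1. ∎
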